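\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Ab}{\mathbb{A}}

\begin{document}

\title{Hurwitz Surfaces as Local Maxima of the Systole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the second moment of the cycle integrals of a weight 4 cusp form along the shortest geodesics of a Hurwitz surface of prime level. It follows that for almost all primes $p\equiv\pm1\pmod 7$, the Hurwitz surfaces with group $\PSL_{2}(\Fb_{p})$ are strict local maxima of the systole on Teichm\"{u}ller space.
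\end{abstract}

\maketitle

\section{Introduction}

For a closed hyperbolic surface $X$ of genus $g$, let $\sys(X)$ be the length of its shortest closed geodesics, which are called its \emph{systoles}. This defines a continuous function on the Teichm\"{u}ller space $\mathcal{T}_{g}$, analogous to the Hermite invariant of a Euclidean lattice. Its local maxima correspond to extreme lattices. Schmutz characterized them in \cite{Sc1} by a criterion of Voronoi type (see also \cite{Ba} and \cite{Ak}), and showed that the Klein quartic is one of them. Infinite families of local maxima were constructed in \cite{Sc1}, \cite{Ha}, and \cite{FR}, from geometric building blocks on which the systoles can be located explicitly.

Arithmetic provides another supply of candidates. The paper \cite{Sc2} proved that the principal congruence subgroups of $\SL_{2}(\mathbb{Z})$ maximize the systole among surfaces with the same genus and number of cusps. For closed surfaces, Buser and Sarnak \cite{BS} and Katz, Schaps, and Vishne \cite{KSV} showed that principal congruence covers have systole at least $\frac{4}{3}\log g-O(1)$. Are these surfaces extremal as well? We refer to the survey \cite{Sc3} for the background of this question. To our knowledge it has not been answered, even locally, for any infinite family of closed congruence surfaces.

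The Hurwitz surfaces are the basic example. Let $F:=\mathbb{Q}\big(\cos\frac{2\pi}{7}\big)$, let $B$ be a quaternion algebra over $F$ ramified exactly at two real places, and let $\Gamma\subseteq\SL_{2}(\Rb)$ be the group of elements of reduced norm 1 in a maximal order $\Oc$ of $B$. Then $\Gamma/\{\pm1\}$ is the triangle group of signature $(2,3,7)$ (see \cite{Sh}). A prime $p\equiv\pm1\pmod 7$ splits into three primes $\pf$ of $F$, and each of them gives a quotient of the upper half-plane
\[X(\pf):=\Gamma(\pf)\backslash\mathcal{H},\qquad\Gamma(\pf):=\Gamma\cap(1+\pf\Oc),\qquad\text{of genus}\quad g=1+\frac{p(p^{2}-1)}{168}.\]
These are the three Hurwitz surfaces with group $\PSL_{2}(\Fb_{p})$ found in \cite{Ma} (see \cite{Dz}). We answer the local question for almost all of them.

\begin{thm} \label{locmax}
There is a constant $\delta>0$ such that, for all but $O(T^{1-\delta})$ of the primes $p \leq T$ with $p\equiv\pm1\pmod 7$, each of the three surfaces $X(\pf)$ with $\pf|p$ is a strict local maximum of the systole on $\mathcal{T}_{g}$.
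\end{thm}

The tangent space of $\mathcal{T}_{g}$ at $X(\pf)$ is the space $S_{4}\big(\Gamma(\pf)\big)$ of cusp forms of weight 4. The derivative $dL_{c}(\varphi)$ of the length of a closed geodesic $c$ in the direction $\varphi$ is the real part of a cycle integral of $\varphi$ (see Equation \eqref{Gardiner} below). The main task is to show that no non-zero $\varphi$ makes all of these derivatives vanish as $c$ runs over the systoles. We prove more. Set
\[\|\varphi\|^{2}:=\frac{1}{\operatorname{area}X(\pf)}\int_{X(\pf)}|\varphi(z)|^{2}y^{4}\frac{dxdy}{y^{2}},\qquad z=x+iy.\]

\begin{thm} \label{frame}
For a suitable $\delta>0$, and for $p$ outside a set of primes as in Theorem \ref{locmax}, there are weights $w_{c}\geq0$ on the systoles $c$ of $X(\pf)$, with sum $1$, such that
\[\sum_{c}w_{c}\,dL_{c}(\varphi)^{2}=\Big(\frac{4}{3}+O(p^{-\delta})\Big)\sys\big(X(\pf)\big)\|\varphi\|^{2}\qquad\text{for all }\varphi \in S_{4}\big(\Gamma(\pf)\big).\]
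The implied constant is absolute.
\end{thm}

\begin{rmk}
The local maxima from Theorem \ref{locmax} have systole $\frac{4}{3}\log g+O(1)$, by Lemma \ref{shortest}.
\end{rmk}

\begin{rmk}
We do not prove that $X(\pf)$ is a global maximum, and we do not treat all large primes. Up to finitely many, the primes that we omit are those for which the trace of a systole has a Galois conjugate very close to $-2$. The precise condition is in Theorem \ref{moment}. The remaining finite set is not effective, because we use Siegel's theorem.
\end{rmk}

The second moment in Theorem \ref{frame} is an integral of correlations between the values of $\varphi$ at two points of a systole. When their distance is a small multiple of $\log p$, the correlation is determined by the equidistribution of closed geodesics on $\Gamma\backslash\mathcal{H}$. This goes back to Duke \cite{Du}, and we obtain the form that we need by the method of \cite{CU} (see also \cite{ELMV}). But the distance goes up to about $2\log p$, and there are far too few systoles for segments of that length to equidistribute.

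The new point is that it suffices to know where these segments lie in the finite group $\SL_{2}(\Fb_{p})$. Cutting a systole factors a quaternion of bounded reduced norm. By counting such factorizations we show that the segments do not concentrate on a coset of any proper subgroup. The flattening theorem of Bourgain and Gamburd \cite{BG}, which rests on the work of Helfgott \cite{He}, then bounds all the remaining correlations, uniformly in $\varphi$.

Section \ref{Quat} describes the systoles of $X(\pf)$ and reduces Theorem \ref{locmax} to Theorem \ref{frame}. Section \ref{Lat} contains the lattice point estimates. In Section \ref{Cyc} we construct the weights, prove the main theorem, and evaluate the correlations on which its proof relies.

\section{Quaternion Orders and Modular Forms \label{Quat}}

Throughout, $\pf$ is a prime of $F$ whose norm $p$ is a sufficiently large rational prime. Implied constants may depend on an arbitrarily small $\epsilon>0$, but never on $\pf$ or on the form $\varphi$. For the facts about quaternion algebras used below, see \cite{Vo}.

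\subsection{The Hurwitz Order}

The field $F$ has narrow class number 1. We write $\Oc_{F}$ for its ring of integers and $\Nm$ for the absolute value of the norm to $\mathbb{Q}$. Its real embeddings are $\sigma_{1}$, $\sigma_{2}$, and $\sigma_{3}$, with $B$ split at $\sigma_{1}$, and we view $B$ inside $M_{2}(\Rb)$ via $\sigma_{1}$.

By strong approximation, all maximal orders of $B$ are conjugate, and $\Gamma/\Gamma(\pf)$ is the group $G:=\SL_{2}(\Fb_{p})$. Since $B$ is split at all finite places, the pairing $\trd(uv)$ from $\Oc\times\Oc$ to $\Oc_{F}$ is perfect. Since $B$ is a division algebra, the quadratic form $\nrd$ is anisotropic over $F$.

Let $\|u\|_{1}$ be the Euclidean norm of the matrix $u \in B$, let $\|u\|_{j}:=\sigma_{j}(\nrd u)^{1/2}$ for $j=2,3$, and define the \emph{height}
\[H(u):=\|u\|_{1}\|u\|_{2}\|u\|_{3}.\]
Then $H(au)=\Nm(a)H(u)$ for $a \in F$, and $H(u)\geq\Nm(\nrd u)^{1/2}\geq1$ for $0 \neq u\in\Oc$. We call $u\in\Oc$ \emph{primitive} if it lies in $\qf\Oc$ for no prime $\qf$ of $F$. Every non-zero element of $\Oc$ is an $\Oc_{F}$-multiple of a primitive one.

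By a \emph{box} we mean a product of three intervals in $F\otimes\Rb=\Rb^{3}$.

\begin{lem} \label{box}
A box of volume $V$ contains $O(1+V/\Nm\mathfrak{a})$ elements of a non-zero ideal $\mathfrak{a}$. It contains at least one if $V/\Nm\mathfrak{a}$ exceeds an absolute constant.
\end{lem}

\begin{proof}
Dividing by a generator, we may take $\mathfrak{a}=\Oc_{F}$. By Dirichlet's theorem, multiplication by a suitable unit makes all three sides comparable to $V^{1/3}$. For such boxes both assertions are clear.
\end{proof}

\subsection{Cycle Integrals and Length Functions}

The geodesic flow is right multiplication by $a_{s}:=\operatorname{diag}(e^{s/2},e^{-s/2})$. A form $\varphi \in S_{4}\big(\Gamma(\pf)\big)$ lifts to the even function $\tilde{\varphi}(h):=j(h,i)^{-4}\varphi(hi)$ on $\Gamma(\pf)\backslash\SL_{2}(\Rb)$, where $j$ is the usual factor of automorphy. We identify $\varphi$ with the tangent vector given by the Beltrami differential $y^{2}\overline{\varphi}$. If $s \mapsto ha_{s}i$ parameterizes a closed geodesic $c$ of length $\ell$, then Gardiner's formula \cite{Ga} reads
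\begin{equation} \label{Gardiner}
dL_{c}(\varphi)=-\int_{0}^{\ell}\Re\tilde{\varphi}(ha_{s})ds.
\end{equation}

The function $\tilde{\varphi}$ is a lowest weight vector in a discrete series representation of weight 4, with normalized matrix coefficient $\cosh(s/2)^{-4}$ at $a_{s}$. Its complex conjugate generates an inequivalent, hence orthogonal, representation. For the invariant probability measure $dh$ we therefore have
\begin{equation} \label{matcoef}
\int_{\Gamma(\pf)\backslash\SL_{2}(\Rb)}\Re\tilde{\varphi}(h)\,\Re\tilde{\varphi}(ha_{s})dh=\frac{\|\varphi\|^{2}}{2\cosh(s/2)^{4}}.
\end{equation}

A triangle group has no deformations, so that $S_{4}(\Gamma)=0$. The criterion of \cite{Sc1} then takes the following form.

\begin{lem} \label{Voronoi}
Assume that for every $\varphi\neq0$ there is a systole $c$ of $X(\pf)$ with $dL_{c}(\varphi)\neq0$. Then $X(\pf)$ is a strict local maximum of $\sys$.
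\end{lem}

\begin{proof}
The sum of $dL_{c}$ over all the systoles is a $G$-invariant real linear form. It factors through the projection onto $S_{4}(\Gamma)=0$, and thus vanishes. By the assumption, $\min_{c}dL_{c}(\varphi)<0$ for every $\varphi\neq0$, and by compactness this minimum is bounded away from 0 on the unit sphere. The finitely many functions $L_{c}$ are smooth, so $\min_{c}L_{c}$ has a strict local maximum at $X(\pf)$. Finally, $\sys\leq\min_{c}L_{c}$, with equality at $X(\pf)$.
\end{proof}

\subsection{Shortest Geodesics}

Set $\ell:=\sys\big(X(\pf)\big)$, and fix $\gamma_{0}\in\Gamma(\pf)$ with translation length $\ell$. The lower bound for $\ell$ in the next lemma is the one from \cite{BS} and \cite{KSV}.

\begin{lem} \label{shortest}
There is a finite set $\mathcal{A}\subseteq\Oc_{F}\setminus\{0\}$, independent of $\pf$, such that $\gamma_{0}=1+\varpi\lambda$ for a generator $\varpi$ of $\pf$ and some $\lambda\in\Oc$ with
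\[\alpha:=\nrd\lambda\in\mathcal{A},\qquad\trd\lambda=-\varpi\alpha,\qquad|\sigma_{1}\varpi| \asymp p,\qquad|\sigma_{2}\varpi|\asymp|\sigma_{3}\varpi|\asymp1.\]
Moreover, $0<\sigma_{j}(\varpi^{2}\alpha)<4$ for $j=2,3$, and $\ell=4\log p+O(1)$.
\end{lem}

\begin{proof}
Take any generator $\varpi$, and let $0\neq\lambda\in\Oc$ have reduced norm $\alpha$. The element $1+\varpi\lambda$ has reduced norm 1 if and only if $\trd\lambda=-\varpi\alpha$, and its trace is then $2-b$ with $b:=\varpi^{2}\alpha$. This element is not $\pm1$, and $B$ is ramified at $\sigma_{2}$ and $\sigma_{3}$. Hence $0<\sigma_{j}b<4$ for $j=2,3$, and
\begin{equation} \label{lowertr}
|\sigma_{1}b| \geq p^{2}\Nm(\alpha)/16.
\end{equation}

In the other direction, Lemma \ref{box} gives some $b'=\varpi^{2}\alpha'\in\pf^{2}$ with $|\sigma_{1}b'| \ll p^{2}$ and $1<\sigma_{j}b'<2$ for $j=2,3$. The polynomial $t^{2}+\varpi\alpha't+\alpha'$ has discriminant $\alpha'(b'-4)$, which is negative at $\sigma_{2}$ and $\sigma_{3}$. It thus has a root in $B$. This root lies in a maximal order, so a conjugate $\lambda'$ of it lies in $\Oc$. Then $1+\varpi\lambda'$ is a non-trivial element of $\Gamma(\pf)$ of trace $2-b'$.

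The number $b$ attached to $\gamma_{0}$ therefore satisfies $|\sigma_{1}b| \ll p^{2}$. Equation \eqref{lowertr} now gives $\Nm(\alpha)\ll1$ and $|\sigma_{1}b| \asymp p^{2}$, whence $\ell=4\log p+O(1)$. As $\Nm(b) \geq p^{2}$, we also get $\sigma_{2}b\asymp\sigma_{3}b\asymp1$. Multiplying $\varpi$ by a unit divides $\alpha$ by its square, so we can place $\alpha$ in a fixed finite set. The estimates for $\varpi$ follow from those for $b$.
\end{proof}

We keep $\varpi$, $\lambda$, and $\alpha$ from now on. The norm of the discriminant of $\Oc_{F}[\lambda]$ is
\begin{equation} \label{Deltadef}
\Delta:=\Nm\big(\alpha(\varpi^{2}\alpha-4)\big) \asymp p^{2}\prod_{j=2}^{3}\big(4-\sigma_{j}(\varpi^{2}\alpha)\big).
\end{equation}

\begin{lem} \label{except}
Given $0<\eta<1$, there are $O_{\eta}(T^{1-\eta/2})$ primes $\pf$ with $p \leq T$ and $\Delta<p^{2-\eta}$.
\end{lem}

\begin{proof}
It suffices to count those with $T/2<p \leq T$. By Equation \eqref{Deltadef}, there is $j\in\{2,3\}$ for which $\sigma_{j}\varpi$ lies within $O(T^{-\eta/2})$ of one of the numbers $\pm2(\sigma_{j}\alpha)^{-1/2}$. By Lemma \ref{shortest}, $\varpi$ then belongs to one of $O(1)$ boxes of volume $O(T^{1-\eta/2})$. Now apply Lemma \ref{box}.
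\end{proof}

The matrix $\lambda$ has real eigenvalues $\xi_{1}$ and $\xi_{2}$, with $|\xi_{1}| \asymp p$ and $|\xi_{2}|\asymp1/p$. Setting $\xi:=\operatorname{diag}(\xi_{1},\xi_{2})$, we have $1+\varpi\xi=\pm a_{\ell}$. Define
\begin{equation} \label{Zdef}
Y:=\Gamma\backslash\SL_{2}(\Rb)\qquad\text{and}\qquad Z:=\{\Gamma h \in Y\,|\,h\xi h^{-1}\in\Oc\}.
\end{equation}
The set $Z$ is a finite union of closed orbits of the flow, and we denote its arc length measure by $ds$. If $\Gamma h \in Z$, then $\pm ha_{\ell}h^{-1}=1+\varpi h\xi h^{-1}$ lies in $\Gamma(\pf)$. Thus every geodesic on $X(\pf)$ lying over an orbit in $Z$ is a systole.

\section{Lattice Points \label{Lat}}

We count quaternions of a given reduced norm by slicing them into conics. This is a familiar device in counting points on quadrics and other varieties (compare \cite{SX} and \cite{HB}).

\subsection{Conics}

\begin{lem} \label{conic}
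Let $n\in\Oc_{F}$ and $P\geq2$. Any affine $F$-plane in $B$ contains $O(P^{\epsilon})$ elements $u\in\Oc$ with $\nrd u=n$ and $\max_{j}\|u\|_{j} \leq P$.
\end{lem}

\begin{proof}
By anisotropy, a line contains at most two such elements. We may thus assume that the direction $\Pi$ of the plane is spanned by two differences $e_{1}$ and $e_{2}$ of such elements. Their Gram determinant $d\in\Oc_{F}$ for the form $\trd(u\overline{v})$ is non-zero.

Let $u'$ be $d$ times the orthogonal projection of $u$ to $\Pi$. By Cramer's rule, $u'\in\Oc$ and $\|u'\|_{j} \leq P^{O(1)}$. The projection of $u$ to $\Pi^{\perp}$ is constant on the plane. Hence $u'$ determines $u$, and $n':=\nrd u'$ is independent of $u$. As there is more than one $u$, we have $n'\neq0$.

Fix one such element $u_{0}'$. The plane $E:=\Pi\overline{u_{0}'}$ contains $n'$, so it is a quadratic field extension of $F$. The product $k:=u'\overline{u_{0}'}$ is an integer of $E$ with relative norm $n'^{2}$. All of its conjugates are at most $P^{O(1)}$ in absolute value, and therefore also at least $P^{-O(1)}$. Since $[E:\mathbb{Q}]=6$, the divisor bound leaves $O(P^{\epsilon})$ choices for the ideal $(k)$. In fields of degree 6, the number of roots of unity is bounded, and the non-zero vectors of the logarithmic unit lattice are bounded away from 0. So each of these ideals arises from $O\big((\log P)^{5}\big)$ elements $k$.
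\end{proof}

\subsection{Hyperplane Sections}

For $1 \ll M \ll p$ and $n\in\mathcal{A}\cup\{1\}$, set
\[\mathcal{B}_{n}(M):=\{u\in\Oc\,|\,\nrd u=n,\ C^{-1}M\leq\|u\|_{1} \leq CM\},\]
where $C$ is a large absolute constant. Elements of this set satisfy $\|u\|_{2}\asymp\|u\|_{3}\asymp1$ and $H(u) \asymp M$. For $0 \neq v\in\Oc$, let $\Lambda_{v}:=\{u\in\Oc\,|\,\trd(uv)=0\}$.

\begin{lem} \label{hyperplane}
Let $v\in\Oc$ be primitive, and let $\Lambda\subseteq\Lambda_{v}$ be an $\Oc_{F}$-submodule of finite index $I$. Then the number of elements of $\mathcal{B}_{n}(M)$ in any translate of $\Lambda$ is
\[\ll p^{\epsilon}\Big(1+M\big(I \cdot H(v)\big)^{-1/3}\Big).\]
\end{lem}

\begin{proof}
As the trace pairing is perfect, $u\mapsto\trd(uv)$ maps $\Oc$ onto $\Oc_{F}$. Its kernel $\Lambda_{v}$ thus has covolume $\asymp H(v)$ in its real span, which has dimension 9. With $J:=I \cdot H(v)$, the dual lattice $\operatorname{Hom}_{\Oc_{F}}(\Lambda,\Oc_{F})$ has covolume $\asymp J^{-1}$. By Minkowski's theorem it contains a non-zero form $\theta$ whose norm is $O(J^{-1/9})$ at each of the three places.

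Fix an element $u_{0}$ of $\mathcal{B}_{n}(M)$ in the translate. For any other such element $u$, the number $\theta(u-u_{0})\in\Oc_{F}$ lies in a fixed box of volume $O(MJ^{-1/3})$. By Lemma \ref{box} it takes $O(1+MJ^{-1/3})$ values. Each value confines $u$ to an affine plane, where Lemma \ref{conic} applies.
\end{proof}

The trace takes $O(M)$ values on $\mathcal{B}_{n}(M)$, so the case $v=1$ gives
\begin{equation} \label{total}
|\mathcal{B}_{n}(M)| \ll p^{\epsilon}M^{2}.
\end{equation}

\begin{cor} \label{subspace}
Let $U$ be a proper subspace of $\Oc/\pf\Oc=M_{2}(\Fb_{p})$. The number of $\gamma\in\mathcal{B}_{1}(M)$ whose reduction lies in $U$ is $\ll p^{\epsilon}(M+M^{2}p^{-1/2})$.
\end{cor}

\begin{proof}
Choose $w\in\Oc\setminus\pf\Oc$ whose reduction annihilates $U$ under the trace pairing. The lattice $\Oc_{F}w+\pf\Oc$ has rank 12 and index $p^{3}$ in $\Oc$. It thus contains some $v\neq0$ with all $\|v\|_{j} \ll p^{1/4}$, and so with $H(v) \ll p^{3/4}$. Non-zero elements of $\pf\Oc$ have height at least $p$, whence $v\notin\pf\Oc$. After dividing by an element of $\Oc_{F}$ prime to $\pf$, we may assume that $v$ is primitive. Its reduction still annihilates $U$, and $H:=H(v)$ satisfies $1 \leq H \ll p^{3/4}$.

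For the elements $\gamma$ in question, $\trd(\gamma v)$ lies in $\pf$ and in a fixed box of volume $O(MH)$. Lemmas \ref{box} and \ref{hyperplane} bound their number by
\[p^{\epsilon}\Big(1+\frac{MH}{p}\Big)\Big(1+\frac{M}{H^{1/3}}\Big) \ll p^{\epsilon}\Big(M+\frac{M^{2}}{p^{1/2}}\Big).\qedhere\]
\end{proof}

\subsection{Cosets of Subgroups}

We now count the factorizations of quaternions having the same trace and norm as $\lambda$.

\begin{prop} \label{factor}
Let $\mathcal{C}$ be a coset of a proper subgroup of $G$, and let $1 \ll M \ll p$. The number of pairs
\[(\gamma,u)\in\mathcal{B}_{1}(M)\times\mathcal{B}_{\alpha}(p/M)\quad\text{with}\quad\trd(\gamma u)=-\varpi\alpha\quad\text{and}\quad\gamma\bmod\pf\in\mathcal{C}\]
is $\ll p^{1+\epsilon}(M^{-1/3}+p^{-1/18})$.
\end{prop}

\begin{proof}
By Dickson's classification, a proper subgroup of $G$ lies in a Borel subgroup, lies in the normalizer of a torus, or has order at most 120. A coset of a Borel subgroup is annihilated by a matrix of rank 1, and a coset of a torus spans a subspace of dimension at most 2. So $\mathcal{C}$ is covered by at most 120 proper subspaces $U \subseteq M_{2}(\Fb_{p})$, none of which is the full annihilator of an invertible matrix. We fix such a $U$, and count the pairs for which $\gamma$ reduces into $U$.

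Assume first that $M \leq p^{2/3}$. Corollary \ref{subspace} bounds the number of elements $\gamma$. Each of them is primitive of height $\asymp M$, so by Lemma \ref{hyperplane} it occurs with $\ll p^{\epsilon}(1+pM^{-4/3}) \ll p^{1+\epsilon}M^{-4/3}$ elements $u$. The number of pairs is thus
\[\ll p^{1+\epsilon}\big(M^{-1/3}+M^{2/3}p^{-1/2}\big) \leq p^{1+\epsilon}\big(M^{-1/3}+p^{-1/18}\big).\]

Assume now that $M>p^{2/3}$. By Equation \eqref{total} there are $\ll p^{2+\epsilon}M^{-2}$ elements $u$. Fix one of them. Since $\nrd u\in\mathcal{A}$, it is invertible modulo $\pf$, and it is a multiple of a primitive element $v$ with $H(v) \asymp p/M$. By the property of $U$, there is $w\in\Oc$ whose reduction annihilates $U$ and is not a multiple of the reduction of $v$. The module $\Lambda_{v}$ is a direct summand of $\Oc$, so it reduces onto the annihilator of $v$ in $M_{2}(\Fb_{p})$. Hence
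\[\Lambda:=\{e\in\Lambda_{v}\,|\,\trd(ew)\in\pf\}\]
has index $p$ in $\Lambda_{v}$. All the elements $\gamma$ occurring with $u$ lie in one translate of $\Lambda$. By Lemma \ref{hyperplane}, the number of pairs is
\[\ll p^{2+\epsilon}M^{-2}\big(1+M^{4/3}p^{-2/3}\big) \ll p^{8/9+\epsilon}.\qedhere\]
\end{proof}

\section{Cycle Integrals along Systoles \label{Cyc}}

\subsection{Measures on Closed Geodesics}

The weights in Theorem \ref{frame} come from the following quantitative form of Duke's theorem. It is deduced from Waldspurger's formula and subconvexity in the standard way, with a Hecke operator accounting for the conductor of $\Oc_{F}[\lambda]$.

\begin{prop} \label{Duke}
There are absolute constants $\delta_{1}>0$ and $r\in\mathbb{N}$, and a flow-invariant probability measure $\mu$ on $Z$, such that $\mu\ll\Delta^{-1/2+\epsilon}ds$ (as an inequality of measures) and
\[\bigg|\int_{Z}\Psi d\mu-\int_{Y}\Psi dh\bigg|\ll\Delta^{-\delta_{1}}\|\Psi\|_{C^{r}}\qquad\text{for every }\Psi \in C^{\infty}(Y).\]
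\end{prop}

\begin{proof}
Let $K:=F(\lambda)$, let $\chi$ be the character of $K/F$, and let $\Delta_{0}$ be the norm of the relative discriminant. We have $\Oc_{F}[\lambda]=\Oc_{F}+\ff\Oc_{K}$ for an ideal $\ff$, and $\Delta=\Delta_{0}\Nm(\ff)^{2}$. Conjugating $\lambda$ by an element of $B^{\times}$ does not change $Z$, so we may assume that $\Oc_{K}\subseteq\Oc$. Choose $h_{0}\in\SL_{2}(\Rb)$ with $h_{0}\xi h_{0}^{-1}=\lambda$.

As $F$ has narrow class number 1, strong approximation gives
\[Y=B^{\times}\backslash B_{\Ab}^{\times}/\Ab_{F}^{\times}W,\qquad W:=\widehat{\Oc}^{\times}B_{\sigma_{2}}^{\times}B_{\sigma_{3}}^{\times}.\]
An element of $B_{\Ab}^{\times}$ with finite part $h_{f}$ and $\sigma_{1}$-component $h_{1}$ represents a point of $Z$ exactly when $h_{1}\xi h_{1}^{-1}$ lies in its associated maximal order $B \cap h_{f}\widehat{\Oc}h_{f}^{-1}$.

Let $\mathbf{T}$ be the torus $K^{\times}/F^{\times}$. Let $\mu_{0}$ be the image in $Y$ of the Haar probability measure of $\mathbf{T}(F)\backslash\mathbf{T}(\Ab)$ under $t \mapsto th_{0}$, and let $Z_{0}$ be its support. Comparing $\sigma_{1}$-components shows that this map is injective modulo the image of $\Ab_{K}^{\times} \cap W$. Thus $\mu_{0}=m_{0}^{-1}ds$ on $Z_{0}$, where the class number formula and Siegel's theorem give
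\[m_{0}\asymp\Delta_{0}^{1/2}L(1,\chi)\gg\Delta_{0}^{1/2-\epsilon}.\]

Let $T_{\ff}$ be the Hecke operator that averages over the maximal orders at distance $\operatorname{ord}_{\qf}\ff$ in the Bruhat--Tits tree at every $\qf$. There are at least $\Nm(\ff)$ such orders. We define $\mu$ by $\int\Psi d\mu:=\int T_{\ff}\Psi d\mu_{0}$. It is a flow-invariant probability measure. If a maximal order contains $\Oc_{K}$, then each of these neighbors contains $\ff\Oc_{K}$, and hence $\lambda$. So $\mu$ is supported on $Z$.

The vertices of a tree whose orders contain $\Oc_{K}$ form a point, an edge, or a line, and at most two of them lie at a given distance from a given vertex. A point of $Z$ therefore has at most $\prod_{\qf|\ff}2$ neighbors in $Z_{0}$, counted with multiplicity. The density of $\mu$ with respect to $ds$ is thus $\ll m_{0}^{-1}\Nm(\ff)^{-1+\epsilon}$, which is the first assertion.

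For the second one, note that the only characters occurring in $L^{2}(Y)$ are trivial, again because of the class number. The complement of the constants has an orthonormal basis of $\operatorname{SO}(2)$-eigenvectors $\Phi$, each lying in an infinite-dimensional automorphic representation $\pi$. Let $E_{\Phi}\geq1$ be the eigenvalue of $\Phi$ under a fixed positive elliptic operator, formed from the Casimir operators of $\SL_{2}(\Rb)$ and $\operatorname{SO}(2)$. Waldspurger's formula (\cite{Wa}, or Theorem 1.4 of \cite{YZZ}) states that
\[\bigg|\int\Phi d\mu_{0}\bigg|^{2}=\frac{C_{0}}{m_{0}}\cdot\frac{L(\frac{1}{2},\pi)L(\frac{1}{2},\pi\otimes\chi)}{L(1,\chi)L(1,\pi,\operatorname{Ad})} \cdot I_{1}\prod_{\qf\text{ ramified in }K}I_{\qf}.\]
Here $C_{0}$ is a constant and the $L$-functions have no Gamma factors. The factor $I_{1}$ is the integral of the matrix coefficient of $\Phi$ over the diagonal torus of $\operatorname{PGL}_{2}(\Rb)$. The factor $I_{\qf}$ is its integral over the compact group $\mathbf{T}(F_{\qf})$, of volume 2, divided by the corresponding local $L$-factors.

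The bound $\frac{7}{64}$ towards the Ramanujan conjecture \cite{BB} shows that $I_{1}$ and all the $I_{\qf}$ are uniformly bounded. It also shows that the eigenvalue of $T_{\ff}$ on $\Phi$ is $O\big(\Nm(\ff)^{-1/4}\big)$. By Theorem 1.1 of \cite{MV}, a central $L$-value on $\operatorname{GL}_{2}$ over $F$ with analytic conductor $Q$ is $O(Q^{1/4-\delta_{0}})$, for an absolute $\delta_{0}>0$. The conductors of $\pi$ and $\pi\otimes\chi$ are $\ll E_{\Phi}^{O(1)}$ and $\ll E_{\Phi}^{O(1)}\Delta_{0}^{2}$ respectively. Finally, $L(1,\pi,\operatorname{Ad}) \gg E_{\Phi}^{-O(1)}$ by \cite{Br}. Altogether,
\[\bigg|\int\Phi d\mu\bigg| \ll E_{\Phi}^{O(1)}\Delta_{0}^{-\delta_{0}+\epsilon}\Nm(\ff)^{-1/4} \ll E_{\Phi}^{O(1)}\Delta^{-\delta_{1}}.\]
Expanding $\Psi$ in this basis and using Weyl's law on the compact manifold $Y$ gives the second assertion, once $r$ is large enough.
\end{proof}

\subsection{The Second Moment}

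We fix the absolute constants
\begin{equation} \label{consts}
c_{0}:=\min\Big\{\frac{1}{3},\frac{\delta_{1}}{2r}\Big\}\qquad\text{and}\qquad\eta:=\frac{c_{0}}{6}.
\end{equation}
Take $\varphi \in S_{4}\big(\Gamma(\pf)\big)$ with $\|\varphi\|=1$. Let $\rho$ be the right regular representation of $G$ on $L^{2}(G)$, with the uniform probability measure. We collect the values of $\Re\tilde{\varphi}$ on all the sheets of the covering into the function
\[\mathbf{f}:\SL_{2}(\Rb) \to L^{2}(G),\qquad\mathbf{f}(h):=\big(\Re\tilde{\varphi}(\beta h)\big)_{\beta \in G}.\]
It satisfies $\mathbf{f}(\gamma h)=\rho(\gamma)\mathbf{f}(h)$ for $\gamma\in\Gamma$. As $S_{4}(\Gamma)=0$, it takes values in the complement $L_{0}^{2}(G)$ of the constants.

The holomorphic vector-valued function $(\varphi|_{4}\beta)_{\beta \in G}$ has $L^{2}$-norm $O(1)$ on any fixed compact subset of $\mathcal{H}$. Cauchy's estimates and the compactness of $Y$ therefore give
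\begin{equation} \label{derbd}
\sup_{h}\|D\mathbf{f}(h)\|\ll_{D}1
\end{equation}
for every left-invariant differential operator $D$, uniformly in $\pf$ and $\varphi$. We define the \emph{correlation}
\begin{equation} \label{Rdef}
R(s):=\int_{Z}\big\langle\mathbf{f}(h),\mathbf{f}(ha_{s})\big\rangle d\mu(\Gamma h).
\end{equation}

\begin{thm} \label{moment}
There is an absolute constant $\delta>0$ such that if $\Delta \geq p^{2-\eta}$, then
\[\int_{Z}\bigg\|\int_{0}^{\ell}\mathbf{f}(ha_{s})ds\bigg\|^{2}d\mu(\Gamma h)=\Big(\frac{4}{3}+O(p^{-\delta})\Big)\ell.\]
\end{thm}

\begin{proof}
For $\Gamma h \in Z$, the function $s\mapsto\mathbf{f}(ha_{s})$ has period $\ell$. As $\mu$ is flow-invariant, $R$ is even and has period $\ell$, and the left hand side equals $\ell\int_{-\ell/2}^{\ell/2}R(s)ds$. Propositions \ref{near} and \ref{far} below show that
\[R(s)=\tfrac{1}{2}\cosh(s/2)^{-4}+O(p^{-\delta'})\qquad\text{for }|s|\leq\ell/2,\]
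with an absolute $\delta'>0$. It remains to note that $\ell=4\log p+O(1)$ and that $\int_{\Rb}\cosh(s/2)^{-4}ds=\frac{8}{3}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{locmax} and \ref{frame}]
By Lemma \ref{except}, the condition $\Delta \geq p^{2-\eta}$ holds for all three primes above $p$, for all but $O(T^{1-\eta/2})$ of the primes $p \leq T$. For $\Gamma h \in Z$ and $\beta \in G$, the curve $s\mapsto\beta ha_{s}i$ is a systole $c$ of $X(\pf)$. By Equation \eqref{Gardiner}, the $\beta$-coordinate of $\int_{0}^{\ell}\mathbf{f}(ha_{s})ds$ is $-dL_{c}(\varphi)$.

Let $w_{c}$ be the probability of obtaining $c$ when $\Gamma h$ is chosen according to $\mu$ and $\beta$ is chosen uniformly. These weights do not depend on $\varphi$, and with them Theorem \ref{moment} becomes Theorem \ref{frame}. For large $p$ the right hand side there is positive for every $\varphi\neq0$, so Lemma \ref{Voronoi} yields Theorem \ref{locmax}.
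\end{proof}

\subsection{Correlation Integrals}

We assume from now on that $\Delta \geq p^{2-\eta}$. Short segments are handled by equidistribution.

\begin{prop} \label{near}
For $0 \leq s \leq c_{0}\log p$ we have $R(s)=\frac{1}{2}\cosh(s/2)^{-4}+O(p^{-\delta_{1}/2})$.
\end{prop}

\begin{proof}
The integrand in Equation \eqref{Rdef} is a smooth function $\Psi$ on $Y$, whose mean is given by Equation \eqref{matcoef}. The adjoint action of $a_{s}$ has norm $O(e^{s})$, so Equation \eqref{derbd} gives $\|\Psi\|_{C^{r}} \ll e^{rs} \leq p^{\delta_{1}/2}$. Since $\Delta \geq p$, the result follows from Proposition \ref{Duke}.
\end{proof}

For long segments we need the following known consequence of \cite{BG}. Given a measure $\nu$ on $G$, we write $\rho(\nu):=\sum_{\beta}\nu(\beta)\rho(\beta)$ and $\|\nu\|_{2}^{2}:=\sum_{\beta}\nu(\beta)^{2}$.

\begin{lem} \label{gap}
For every $\kappa>0$ there is $\delta_{2}>0$ such that the following holds for large $p$. If a probability measure $\nu$ on $G$ gives mass at most $p^{-\kappa}$ to every coset of every proper subgroup, then $\rho(\nu)$ has norm at most $p^{-\delta_{2}}$ on $L_{0}^{2}(G)$.
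\end{lem}

\begin{proof}
Set $\kappa':=\min\{\frac{\kappa}{2},\frac{1}{4}\}$. Proposition 2 of \cite{BG} provides $\epsilon'>0$ with the following property, for large $p$. If $\omega$ is a symmetric probability measure on $G$ such that $\max\omega<p^{-\kappa'}$, $\|\omega\|_{2}>p^{-3/2+\kappa'}$, and $\omega*\omega$ gives mass less than $p^{-\kappa'}$ to every proper subgroup, then $\|\omega*\omega\|_{2}<p^{-\epsilon'}\|\omega\|_{2}$.

Let $\omega$ be the convolution of $\nu$ with its reflection. The hypothesis on cosets is preserved by reflection and by convolution, so it holds for all the powers of $\omega$. Repeated squaring thus gives $n=O_{\kappa}(1)$ with $\|\omega^{*n}\|_{2} \leq p^{-5/4}$. Then the trace of $\rho(\omega)^{2n}$ is $|G|\cdot\|\omega^{*n}\|_{2}^{2} \leq p^{1/2}$. A non-trivial irreducible representation of $G$ has dimension at least $\frac{p-1}{2}$, so every eigenvalue of $\rho(\omega)$ on $L_{0}^{2}(G)$ has at least this multiplicity. These eigenvalues are therefore $O(p^{-1/(4n)})$. As $\rho(\omega)=\rho(\nu)\rho(\nu)^{*}$, the lemma follows.
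\end{proof}

\begin{prop} \label{far}
There is an absolute constant $\delta_{3}>0$ such that $R(s) \ll p^{-\delta_{3}}$ for $c_{0}\log p \leq s\leq\ell/2$.
\end{prop}

\begin{proof}
Fix a relatively compact Borel set $\Omega$ such that $\SL_{2}(\Rb)$ is the disjoint union of the sets $\gamma\Omega$ with $\gamma\in\Gamma$, and view $\mu$ as a measure on $\Omega$. For $h\in\Omega$ we write
\[ha_{s}=\gamma_{h}h',\qquad\text{with }\gamma_{h}\in\Gamma\text{ and }h'\in\Omega.\]
Set $M:=e^{s/2}$. Then $p^{c_{0}/2} \leq M \ll p$ by Lemma \ref{shortest}, and $\gamma_{h}\in\mathcal{B}_{1}(M)$.

We first bound the probability that $\gamma_{h}$ reduces into a coset $\mathcal{C}$ of a proper subgroup of $G$. If $\Gamma h \in Z$, then
\[u_{h}:=\gamma_{h}^{-1}h\xi h^{-1}=h'\begin{pmatrix} \xi_{1}/M & 0 \\ 0 & \xi_{2}M\end{pmatrix}h^{-1}\]
lies in $\Oc$. Since $|\xi_{1}| \asymp p$, $|\xi_{2}|\asymp1/p$, and $M \ll p$, we have $u_{h}\in\mathcal{B}_{\alpha}(p/M)$. Moreover, $\trd(\gamma_{h}u_{h})=-\varpi\alpha$. The pair $(\gamma_{h},u_{h})$ determines $h\xi h^{-1}$, and hence determines $h$ up to sign and the flow. So the elements $h\in\Omega$ producing a given pair have total arc length $O(1)$. Propositions \ref{factor} and \ref{Duke} and Equation \eqref{consts} now give
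\[\mu\{h\,|\,\gamma_{h}\bmod\pf\in\mathcal{C}\}\ll\Delta^{-1/2+\epsilon}p^{1+\epsilon}\big(p^{-c_{0}/6}+p^{-1/18}\big) \ll p^{-c_{0}/12+3\epsilon}.\]
For large $p$ this probability is therefore at most $p^{-14\tau}$, where $\tau:=c_{0}/200$.

Next, partition $\Omega$ into $O(p^{3\tau})$ Borel sets $\Omega_{i}$ of diameter at most $p^{-\tau}$, and choose $h_{i}\in\Omega_{i}$. Let $\mu_{ij}$ be the probability that $h\in\Omega_{i}$ and $h'\in\Omega_{j}$. When it is positive, let $\nu_{ij}$ be the distribution of $\gamma_{h}\bmod\pf$ conditioned on this event. Since $\mathbf{f}(ha_{s})=\rho(\gamma_{h})\mathbf{f}(h')$, Equation \eqref{derbd} gives
\[R(s)=\sum_{i,j}\mu_{ij}\big\langle\mathbf{f}(h_{i}),\rho(\nu_{ij})\mathbf{f}(h_{j})\big\rangle+O(p^{-\tau}).\]
There are $O(p^{6\tau})$ terms, so those with $\mu_{ij}<p^{-7\tau}$ contribute $O(p^{-\tau})$. In every other term, $\nu_{ij}$ gives mass at most $p^{-7\tau}$ to each coset of a proper subgroup. The vectors $\mathbf{f}(h_{j})$ are bounded and lie in $L_{0}^{2}(G)$, so by Lemma \ref{gap} with $\kappa=7\tau$ these terms contribute $O(p^{-\delta_{2}})$ in total. We can thus take $\delta_{3}:=\min\{\tau,\delta_{2}\}$.
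\end{proof}

\end{document}
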